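\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\def\e{\varepsilon}
\def\s{\sigma}
\def\l{\lambda}
\def\pp{\partial}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\HH{\mathbb H^m}
\def\M{\widetilde M}
\def\Gb{\overline G}
\def\KK{\mathsf K}
\def\NN{\mathcal N}
\def\QQ{\mathcal Q}
\def\DD{\mathcal D}
\def\LL{\mathcal L}
\def\BB{\mathcal B}
\def\dd{\mathfrak d}
\def\bA{\mathbf A}
\def\bB{\mathbf B}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Critical points of the stochastic entropy]{Critical points of the stochastic entropy for compact negatively curved spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

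\begin{abstract}
In every dimension $m\geq4$, we construct closed manifolds which carry no locally symmetric metric, but carry a negatively curved metric that is critical for the stochastic entropy among all metrics of the same volume. This answers a question of Ledrappier and Shu in the negative.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $m$ and negative sectional curvature. Write $\M$ for its universal cover and $p(t,x,y)$ for the kernel of $e^{t\Delta}$ on $\M$. The \emph{stochastic entropy}, defined by Kaimanovich (\cite{K}), is
\[
h(g):=\lim_{t\to+\infty}-\frac1t\int_{\M}p(t,x,y)\ln p(t,x,y)\,d\Vol(y).
\]
Ledrappier and Shu proved that $h$ is differentiable along curves of negatively curved metrics, first for conformal changes (\cite{LS1}) and then in general (\cite{LS2}). Call $g$ \emph{critical} if $\l\mapsto h(g^\l)$ has derivative zero at $0$ for every $C^3$ curve of $C^3$ metrics of constant volume with $g^0=g$. They showed that locally symmetric metrics are critical. On a surface all metrics are critical, because $h$ depends only on the area (see \cite{BEH} for recent work on surfaces).

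In the introduction of \cite{LS1}, they asked whether the locally symmetric metrics are the only critical ones in dimension greater than $3$. The problem of describing the critical metrics is raised again in \cite{LS2}. We show that the answer is no in each of these dimensions.

\begin{theo}\label{main}
Let $m\geq4$ and $\e>0$. There is a closed connected $m$-dimensional manifold $M$ with a smooth metric $g$ such that
\begin{itemize}
\item[i)] the sectional curvature of $g$ lies in $[-1-\e,-1+\e]$;
\item[ii)] $g$ is critical for the stochastic entropy;
\item[iii)] $M$ is not homotopy equivalent to a closed locally symmetric manifold.
\end{itemize}
There are infinitely many homotopy types of such manifolds.
\end{theo}

The first step is to write criticality as an equation on $\M$ which makes no reference to the compact quotient. Let $G$ be the Green function of $\M$ and let $\nu_x$ be the harmonic measure on $\pp\M$ seen from $x$. For a base point $o$, the Na\"im kernel (\cite{Na}) is
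\[
\Theta_o(\xi,\eta):=\lim_{y\to\xi,\ z\to\eta}\frac{G(y,z)}{G(y,o)G(o,z)}.
\]
We define the \emph{entropy tensor} $T_g$ from the logarithmic energy of the harmonic measures:
\begin{equation}\label{def-T}
W(x,y):=\iint\ln\Theta_o(\xi,\eta)\,d\nu_x(\xi)\,d\nu_y(\eta),\qquad T_g(x):=d_xd_yW(x,y)\big|_{y=x}.
\end{equation}
It is a symmetric $2$-tensor, independent of $o$. It behaves like the Ricci tensor: it is invariant under scaling and satisfies the contracted Bianchi identity. It is, however, not local.

\begin{theo}\label{EL}
Let $(M,g)$ be a smooth closed connected negatively curved manifold with $m\geq3$. For a $C^1$ curve of $C^3$ metrics with $g^0=g$ and initial velocity $S$,
\[
\frac{d}{d\l}\Big|_{\l=0}\big(h(g^\l)\Vol(M,g^\l)\big)=-\int_M\Big\langle S,\ T_g-\frac12(\tr T_g)g\Big\rangle\,d\Vol.
\]
The metric $g$ is critical if and only if $T_g=\frac{h(g)}{m}\,g$.
\end{theo}

Another expression of this derivative, involving a Poisson equation along the stable foliation, is in \cite{LS2}. Our proof is independent of it.

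The second step, and the main one, is to solve the equation near any metric that is almost hyperbolic in $L^2$. Let $R$ be the curvature tensor of a metric $g_0$ and let $R_{-1}$ be the algebraic curvature tensor of constant curvature $-1$. Set
\[
\dd(x):=\max_{d(x,y)\leq10}\ \sum_{j=0}^{10}\big|\nabla^j(R-R_{-1})\big|(y),\qquad \e(g_0):=\|\dd\|_{L^\infty(M)}+\|\dd\|_{L^2(M)}.
\]

\begin{theo}\label{perturb}
Let $m\geq3$, $\alpha\in(0,1)$ and $\iota>0$. There are $\e_0,C>0$ with the following property. If $(M,g_0)$ is a smooth closed connected $m$-manifold with injectivity radius at least $\iota$ and $\e(g_0)\leq\e_0$, then $M$ carries a smooth critical metric $g$ with $\|g-g_0\|_{C^{2,\alpha}}\leq C\e(g_0)$.
\end{theo}

The constants do not depend on the volume or the diameter of $M$. This matters for the last step, which provides the manifolds.

\begin{theo}\label{examples}
Let $m\geq4$. There is a sequence of closed connected $m$-manifolds $(M_j,g_j)$, with injectivity radii bounded below, volumes tending to infinity and $\e(g_j)\to0$, none of which is homotopy equivalent to a closed locally symmetric manifold.
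\end{theo}

The plan of perturbing an almost hyperbolic metric comes from Einstein geometry. The Einstein analogue of Theorem \ref{perturb} is due to Tian and to Hamenst\"adt and J\"ackel (\cite{HJ1}). The Einstein analogue of Theorem \ref{main} was proved by Fine and Premoselli for $m=4$ (\cite{FP}) and by Hamenst\"adt and J\"ackel for $m\geq4$ (\cite{HJ2}), on the branched covers of Gromov and Thurston (\cite{GT}). These two works use an explicit Einstein metric near the branch locus, and we have no such model for our equation. We use instead cone manifolds whose singular locus is fixed while the cone angles tend to $2\pi$. Subgroup separability enters their construction as it does in \cite{Ag} and \cite{HJ2}. The proof that they are not hyperbolic adapts the regluing argument of \cite{GT}.

For Einstein metrics the linearized equation is inverted by a Bochner formula, which is not enough here. We show that on transverse traceless tensors the nonlocal part of the linearization is governed by a \emph{positive} measure on $(0,+\infty)$. The invariance of $T_g$ under diffeomorphisms forces this measure to have mass one, and the required spectral gap follows by convexity. Spectral computations of second variations at a hyperbolic metric were made earlier by Flaminio for the entropies of the geodesic flow (\cite{Fl}) and by Mohsen for the bottom of the spectrum (\cite{Moh}).

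Our method gives no example in dimension $3$. We also do not treat the critical points of the linear drift, or those of the topological entropy, about which the same question was asked in \cite{KKW}. Theorem \ref{main} does not bear on the conjectures of Katok and Sullivan, where two natural measures are assumed to coincide. A proof of Katok's conjecture is announced in \cite{O}.

Section 2 defines the entropy tensor and computes its differential. Section 3 studies the linearized equation on hyperbolic space, and Section 4 transfers the result to almost hyperbolic manifolds. Theorem \ref{examples} is proved in Section 5 and the other theorems in Section 6.

\section{The entropy tensor}

In this section we work on a simply connected manifold and no group is assumed to act. Throughout the paper, $m\geq3$ and $\alpha\in(0,1)$ are fixed, and
\[
n:=m-1,\qquad c:=n^2/m.
\]

\subsection{Green, Martin and Na\"im kernels}

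A \emph{background} is a complete simply connected smooth $m$-manifold $(X,g_0)$ with curvature in $[-b^2,-b^{-2}]$ and $|\nabla^jR|\leq b$ for $1\leq j\leq4$. Distances, volumes, derivatives and the raising of indices refer to $g_0$ unless we say otherwise. The positive constants $C,\tau,\kappa$ depend only on $m,\alpha,b$; we decrease $\kappa$ finitely many times. For a tensor $A$, let $|A|_x$ be its $C^{2,\alpha}$ norm on $B(x,1)$, and let $\|A\|_\infty:=\sup_x|A|_x$.

A \emph{conductivity} is a symmetric $2$-tensor $\s$ with $\|\s-g_0\|_\infty<\e_1$, where $\e_1=\e_1(m,\alpha,b)$ is small. It defines the negatively curved metric
\[
g_\s:=(\det\s)^{1/(m-2)}\s^{-1},
\]
whose Dirichlet form is $\int\s(du,du)\,dx$. The differential of $\s\mapsto g_\s$ at $g_0$ is $A\mapsto-\widehat A$, where
\[
\widehat A:=A-\frac{\tr A}{m-2}\,g_0.
\]
Its inverse is $S\mapsto-S+\frac12(\tr S)g_0$. Harmonic means $g_\s$-harmonic, that is, $\Div(\s\,du)=0$.

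Let $G$ be the Green function of $g_\s$ and $\Gb:=\min(G,1)$. For every small $\kappa>0$, the function $f=(\cosh d(x,\cdot))^{-\kappa}$ satisfies $\Div(\s\,df)\leq-C_\kappa^{-1}f$. With Harnack's inequality this gives
\begin{equation}\label{G-decay}
C^{-1}e^{-Cd(x,y)}\leq\Gb(x,y)\leq Ce^{-\tau d(x,y)},\qquad\int\Gb(x,y)e^{-\kappa d(x,y)}\,dy\leq C_\kappa .
\end{equation}

We use the following results of Ancona (\cite{An}, see also \cite{AS}). The Martin boundary is the geometric boundary $\pp X$, and the Dirichlet problem at infinity is solvable. If $y$ lies on the segment $[x,z]$, then
\begin{equation}\label{Ancona}
C^{-1}\Gb(x,y)\Gb(y,z)\leq\Gb(x,z)\leq C\,\Gb(x,y)\Gb(y,z).
\end{equation}
If the projections on some geodesic of the pairs $\{x,x'\}$ and $\{y,y'\}$ are separated by a segment of length $t\geq C$, then
\begin{equation}\label{strong}
\Big|\ln\frac{G(x,y)G(x',y')}{G(x,y')G(x',y)}\Big|\leq Ce^{-\tau t}.
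\end{equation}
(This is the boundary Harnack inequality, iterated along nested half-spaces as in \cite[Section 6]{AS}.)

Let $k_\xi(x):=\lim_{z\to\xi}G(x,z)/G(o,z)$ be the Martin kernel and $\omega_\xi:=d\ln k_\xi$. Then
\[
d\nu_x(\xi)=k_\xi(x)\,d\nu_o(\xi),\qquad\Theta_x(\xi,\eta)=\frac{\Theta_o(\xi,\eta)}{k_\xi(x)k_\eta(x)}.
\]
We write $(\cdot|\cdot)_x$ for the Gromov product based at $x$.

\begin{lem}\label{kernels}
The following estimates hold.
\begin{itemize}
\item[a)] $|\omega_\xi|\leq C$ and $|\omega_\xi(y)-\omega_\eta(y)|\leq Ce^{-\tau(\xi|\eta)_y}$.
\item[b)] $\Theta_y(\xi,\eta)^{-1}$ is comparable to $\Gb(y,p)^2$, where $p\in[y,\xi)$ is at distance $(\xi|\eta)_y$ from $y$.
\item[c)] If $t:=(\eta|\eta')_y-(\xi|\eta)_y\geq0$, then $|\ln\Theta_y(\xi,\eta)-\ln\Theta_y(\xi,\eta')|\leq Ce^{-\tau t}$.
\item[d)] If $z\in X\cup\pp X$ and $p\in[x,z]$, then $\nu_x\{\xi:\ (\xi|z)_x\geq d(x,p)\}\leq C\,\Gb(x,p)$.
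\end{itemize}
\end{lem}

\begin{proof}
Part a) follows from (\ref{strong}) and the gradient estimate for harmonic functions. In b), the three geodesics joining $y,\xi,\eta$ pass within bounded distance of $p$, and we apply (\ref{Ancona}) to each. In c), the quotient of the two kernels is a limit of the quotients in (\ref{strong}); for bounded $t$ we use b). For $\xi$ in the set considered in d), the ray $[x,\xi)$ passes near $p$. So $k_\xi(x)\leq C\,\Gb(x,p)k_\xi(p)$, and $\nu_p$ is a probability.
\end{proof}

We will use the following notation twice. Given $x,y$ at distance $r>0$, let $\zeta$ be the end of the ray from $y$ through $x$, and let $p_t$ be its point at distance $t$ from $y$. Put $t(\xi):=(\xi|x)_y=r-(\xi|y)_x$. Then $(\xi|\zeta)_y\geq t(\xi)-C$. By d), $\nu_x\{t(\xi)\leq t\}\leq C\,\Gb(x,p_t)$ for $0\le t\le r$. Summing over integers $t$ and using (\ref{G-decay}) and (\ref{Ancona}), we get, for $\kappa\leq\tau/2$,
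\begin{equation}\label{shadow}
\int e^{-\kappa t(\xi)}\,d\nu_x(\xi)\leq C_\kappa e^{-\kappa r},\qquad\int\Gb(y,p_{t(\xi)})^{3/2}\,d\nu_x(\xi)\leq C\,\Gb(x,y).
\end{equation}

\subsection{First properties of the entropy tensor}

By b) and d), the integral $W$ in (\ref{def-T}) converges. It is symmetric and harmonic in each variable. A change of $o$ adds to it a function of the form $f(x)+f(y)$. Hence $\Phi:=d_xd_yW$ and $T_\s(x):=\Phi(x,x)$ depend only on the metric $g_\s$. For a metric $g$, let $\beta_gS:=\Div_gS-\frac12d\tr_gS$ be its Bianchi operator.

\begin{prop}\label{basic}
Let $\s$ be a conductivity and $g=g_\s$.
\begin{itemize}
\item[i)] $|\Phi(x,y)|\leq Ce^{-\kappa d(x,y)}$, and the same holds for the mixed $C^{2,\alpha}$ norm on $B(x,1)\times B(y,1)$.
\item[ii)] $\beta_gT_\s=0$.
\item[iii)] If $g$ is lifted from a closed manifold $M$, then $\int_M\tr_gT_\s\,d\Vol_g=h(g)\Vol(M,g)$.
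\end{itemize}
\end{prop}

\begin{proof}
i) Take $y$ as base point and set $f(\xi):=\int\ln\Theta_y(\xi,\eta)\,\omega_\eta(y)\,d\nu_y(\eta)$. Suppose $(\xi|\xi')_y=t$, and split the integral giving $f(\xi)-f(\xi')$ according to whether $(\xi|\eta)_y\leq t/2$. On the first part use c). On the second use b), d) and the Cauchy--Schwarz inequality. This gives $|f(\xi)-f(\xi')|\leq Ce^{-\kappa t}$. Since $\int\omega_\xi(x)\,d\nu_x(\xi)=0$,
\[
\Phi(x,y)=\int\omega_\xi(x)\otimes\big(f(\xi)-f(\zeta)\big)\,d\nu_x(\xi),
\]
and we apply (\ref{shadow}). The bound on derivatives follows from Schauder estimates in each variable.

ii) Differentiate with respect to $g$, and let primes denote derivatives in $y$. As $W$ is harmonic in $x$ and symmetric, $\nabla^iT_{ij}=W_{i\,i'j'}$ and $\nabla_j\tr T=2W_{i\,i'j'}$.

iii) The function
\[
U(x):=\iint\ln\Theta_x\,d\nu_x\,d\nu_x=W(x,x)-2\int k_\xi(x)\ln k_\xi(x)\,d\nu_o(\xi)
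\]
descends to $M$, and $\Delta_gU=2\tr_gT_\s-2\int|\omega_\xi|_g^2\,d\nu_x$. By Kaimanovich's formula (\cite{K}), the mean over $M$ of $\int|\omega_\xi|_g^2\,d\nu_x$ is $h(g)$.
\end{proof}

On the hyperbolic space $(\HH,g)$, the entropy tensor is a constant multiple of $g$ by symmetry. Closed hyperbolic manifolds have $h=n^2$, so iii) gives $T_g=cg$.

\subsection{The differential of the entropy tensor}

Let $\odot$ be the symmetrized tensor product. For a symmetric $2$-tensor $A$ with $\|A\|_\infty<\infty$, define
\begin{align}
u_A(x,x')&:=-\int A\big(d_yG(x,y),\Phi(y,x')\big)\,dy\ \in T^*_{x'}X,\notag\\
J(x,y)&:=\iint\frac{(dk_\xi\odot dk_\eta)(x)\otimes(dk_\xi\odot dk_\eta)(y)}{\Theta_o(\xi,\eta)}\,d\nu_o(\xi)\,d\nu_o(\eta),\notag\\
L_\s A(x)&:=2\Sym d_xu_A(x,x')\big|_{x'=x}-\int J(x,y)A(y)\,dy.\label{def-L}
\end{align}
The main result of this subsection is the following.

\begin{prop}\label{diff}
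The operator $L_\s$ has the following properties.
\begin{itemize}
\item[i)] $|L_\s A|_x\leq C\int\Gb(x,y)e^{-\kappa d(x,y)}|A|_y\,dy$.
\item[ii)] Let $g_j$ be backgrounds on $X$ with the same constant $b$ and the same unit speed rays from $o$ as $g_0$, and let $\s_j$ be conductivities for them. Suppose that $g_j\to g_0$ in $C^4_{\rm loc}$ and $\s_j\to\s$ in $C^{2,\alpha}_{\rm loc}$. Then $T_{\s_j}\to T_\s$ in $C^{2,\alpha}_{\rm loc}$. Moreover $L_{\s_j}\to L_\s$ in norm, as operators from $C^{2,\alpha}$ tensors supported in a fixed ball to $C^{2,\alpha}$ tensors on a fixed ball.
\item[iii)] If $\s$ and $\s+A$ are conductivities, then $T_{\s+A}-T_\s=\int_0^1L_{\s+sA}A\,ds$.
\end{itemize}
\end{prop}

\begin{proof}
i) By Proposition \ref{basic} i), the right hand side bounds $u_A$ on $B(x,2)\times B(x,2)$. In its first variable, $u_A$ solves
\begin{equation}\label{eq-u}
-\Div(\s\,du_A)=\Div\big(A\,\Phi(\cdot,x')\big).
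\end{equation}
In its second variable, it is the differential of a harmonic function. Schauder estimates in the two variables give the bound for the first term of (\ref{def-L}).

For the second term, fix $x,y$ and put $\Psi(\xi,\eta):=\omega_\xi(y)\odot\omega_\eta(y)/\Theta_y(\xi,\eta)$. Then
\[
J(x,y)=\Sym d_xd_{x'}\iint\Psi\,d\nu_x\,d\nu_{x'}\Big|_{x'=x}.
\]
The function $\Psi$ vanishes on the diagonal. It also satisfies $|\Psi(\xi,\eta)-\Psi(\xi,\eta')|\leq Ce^{-\kappa t}$ with $t=(\eta|\eta')_y$: use a) and c) if $(\xi|\eta)_y\leq t/2$, and b) otherwise. In the formula for $J$ we may replace $\Psi$ by
\[
\Psi'(\xi,\eta):=\Psi(\xi,\eta)-\Psi(\xi,\zeta)-\Psi(\zeta,\eta).
\]
Suppose $t(\xi)\leq t(\eta)$; the other case is symmetric. By b), each of the three terms is at most $C\,\Gb(y,p_{t(\xi)})^2$. By the H\"older estimate, $|\Psi'|\leq Ce^{-\kappa t(\eta)}$. Therefore
\[
|\Psi'(\xi,\eta)|\leq C\,\Gb(y,p_{t(\xi)})^{3/2}\,e^{-\kappa t(\eta)/4}.
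\]
By (\ref{shadow}), $\iint|\Psi'|\,d\nu_x\,d\nu_x\leq C\,\Gb(x,y)e^{-\kappa d(x,y)/4}$. The inequalities of Harnack and Schauder give the same bound for the $C^{2,\alpha}$ norm of $J(\cdot,y)$ on $B(x,1)$.

ii) All the boundaries are identified with the unit sphere at $o$. The Green functions converge, by elliptic estimates, the uniform decay (\ref{G-decay}) and the maximum principle. By (\ref{strong}), $k_\xi(x)$ and $\Theta_o(\xi,\eta)$ are approximated, uniformly in $j$, by the quotients obtained on replacing $\xi,\eta$ by distant points of the corresponding rays. So they converge uniformly, for $x$ in a compact set and $(\xi,\eta)$ away from the diagonal.

Let $f$ be a Lipschitz function on the sphere. By (\ref{shadow}) and comparison of angles, its harmonic extension differs from $f(\xi)$ by $O(e^{-\kappa t})$ at the point at distance $t$ on $[o,\xi)$, uniformly in $j$. Hence the extensions converge, and the measures $\nu_o$ converge weakly. By b) and d), $\ln\Theta_o$ is uniformly integrable. So $W$ and $J$ converge locally uniformly. The assertions now follow from Schauder estimates, applied to harmonic functions and to (\ref{eq-u}).

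iii) First let $A$ have compact support, and let $G^s$ be the Green function for $\s+sA$. The resolvent identity reads
\[
G^s(x,z)=G(x,z)-s\int A\big(d_yG^s(x,y),d_yG(y,z)\big)\,dy.
\]
Put $k^s_\xi(x):=\lim_{z\to\xi}G^s(x,z)/G(o,z)$. Then
\[
k_\xi^s(x)=k_\xi(x)-s\int A\big(d_yG^s(x,y),dk_\xi(y)\big)\,dy.
\]
For continuous $f$, the function $\int fk^s_\xi\,d\nu_o$ is thus harmonic for $\s+sA$, with boundary values $f$. So the harmonic measures of $\s+sA$ are $k^s_\xi(x)\,d\nu_o(\xi)$. In the same way,
\[
\Theta^s(\xi,\eta):=\lim\frac{G^s(y,z)}{G(y,o)G(o,z)}=\Theta_o(\xi,\eta)-s\int A(dk^s_\xi,dk_\eta)\,dy.
\]
Up to a factor $f(\xi)f(\eta)$, this is the Na\"im kernel of $\s+sA$, so we may use it to compute $T_{\s+sA}$. Both $k^s_\xi$ and $\ln\Theta^s$ are differentiable in $s$, uniformly in $\xi,\eta$. Differentiating $W$ at $s=0$, the two measures give the first term of (\ref{def-L}) and the kernel gives the second. The same applies at every $s$, which proves iii) for compact support. In general, multiply $A$ by slowly varying cutoff functions tending to $1$ and use i), ii) and (\ref{G-decay}).
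\end{proof}

\subsection{The equation in a gauge}\label{gauge}

Call a background \emph{$\e$-hyperbolic} if $|\nabla^j(R-R_{-1})|\leq\e$ for $0\leq j\leq4$. From here to the end of Section 4, we take $b=2$ and assume that $\e$ and $\|\s-g_0\|_\infty$ are small in terms of $m$ and $\alpha$. For any fixed small $\delta>0$, we may then assume that $e^{-(n-\delta)d(x,\cdot)}$ is superharmonic outside $B(x,1)$. So we can fix $\kappa\leq1/4$ such that
\begin{equation}\label{L-bound}
|L_\s A|_x\leq C\int e^{-(n+2\kappa)d(x,y)}|A|_y\,dy,
\end{equation}
while the area element of spheres of radius $r\geq1$ has logarithmic derivative at most $n\coth r+\kappa/2$. The operator
\[
\KK f(x):=\int e^{-(n+\kappa)d(x,y)}f(y)\,dy
\]
has a symmetric integrable kernel. It is therefore bounded on $L^\infty$ and on $L^2$ of every quotient of $X$, uniformly.

For a vector field $V$, set $\DD V:=-\LL_Vg_0+(\Div V)g_0$ and $PV:=\nabla^*\nabla V-{\rm Ric}(V)$. The tensor $\DD V$ is the variation of conductivity produced by the flow of $V$. We have
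\begin{equation}\label{identities}
\Div\DD V=PV=-\beta_{g_0}(\LL_Vg_0),\qquad\widehat{\DD V}=-\LL_Vg_0,\qquad\beta_{g_0}\widehat A=\Div A.
\end{equation}
By Kato's inequality, $P$ is invertible on bounded fields and its Green kernel is dominated by that of $-\Delta+n-C\e$. The latter is $O(e^{-(n+1/2)r})$ at infinity. Put $V[A]:=P^{-1}\Div A$. By Schauder estimates, the operator $A\mapsto\LL_{V[A]}g_0$ satisfies (\ref{L-bound}), and it converges as in Proposition \ref{diff} ii) when the backgrounds do. The equation we will solve is $\NN(A)=0$, where
\begin{equation}\label{def-N}
\NN(A):=T_{g_0+A}-c\,g_{g_0+A}-c\,\LL_{V[A]}g_0.
\end{equation}
We write $\NN'(A_0)$ for the differential of $\NN$ at $A_0$, given by Proposition \ref{diff}.

\section{The linearized equation on hyperbolic space}

In this section the background is $(\HH,g)$ and $L:=L_g$. Since $T$ is natural under diffeomorphisms,
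\begin{equation}\label{natural}
L\DD V=c\,\LL_Vg.
\end{equation}
This holds for smooth $V$ with compact support, and then by approximation for $V$ bounded in $C^{3,\alpha}$. Hence $\NN'(0)=\QQ_1$, where for $\vartheta\in[0,1]$,
\[
\QQ_\vartheta A:=c\widehat A+\vartheta L\big(A-\DD V[A]\big).
\]
The tensor $B=A-\DD V[A]$ is divergence free. For such a tensor, the right hand side of (\ref{eq-u}) is $\langle B,\nabla\Phi\rangle$, so $L$ gains a derivative. If $|A|'_y$ denotes the $C^{1,\alpha}$ norm on $B(y,1)$, we obtain
\begin{equation}\label{smoothing}
|\QQ_\vartheta A-c\widehat A|_x\leq C\,\KK^2\big(|A|'\big)(x).
\end{equation}

Let $\pi$ be a unitary representation of ${\rm Isom}(\HH)$ on a separable Hilbert space $\mathcal V$. A tensor field $\bA$ with values in $\mathcal V$ is \emph{equivariant} if $\gamma^*\bA=\pi(\gamma)\bA$ for every isometry $\gamma$. The aim of this section is the following.

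\begin{prop}\label{Liouville}
Let $\vartheta\in[0,1]$. An equivariant symmetric $2$-tensor $\bA$ of class $C^{2,\alpha}$ with $\QQ_\vartheta\bA=0$ is zero.
\end{prop}

We need $G$ and $\Phi$ explicitly. The function $W(x,y)-\frac12W(x,x)-\frac12W(y,y)$ does not depend on $o$. So it is a function $W_0$ of $r=d(x,y)$, or of $q=\cosh r$. It satisfies $\Phi=d_xd_yW_0$ and $\Delta_xW_0=-\tr T_g=-n^2$. Integrating the radial equations,
\begin{equation}\label{explicit}
\frac{dW_0}{dq}=-n^2\int_0^1\frac{v^n\,dv}{\sqrt{1+v^2(q^2-1)}},\qquad\frac{dG}{dq}=-\frac{(q^2-1)^{-m/2}}{\Vol(S^n)}.
\end{equation}
In particular, $W_0$ and $G$ are convex functions of $q$.

\subsection{Transverse traceless tensors}

A symmetric $2$-tensor is \emph{transverse traceless} (TT) if its trace and divergence vanish.

\begin{lem}\label{TT}
For each $\l>2$ there is $\varrho$ with $|\varrho|<1$ such that $LB=-c\varrho B$ for every bounded TT tensor $B$ with $\nabla^*\nabla B=\l B$.
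\end{lem}

\begin{proof}
For divergence free $B$,
\begin{equation}\label{L-TT}
LB(o)=2\Sym\int d_xG(o,y)\otimes\langle B(y),\nabla_y\Phi(y,o)\rangle\,dy-\int J(o,y)B(y)\,dy.
\end{equation}
The kernel is locally integrable and is $O(e^{-(n+\kappa)r})$ at infinity. We use (\ref{L-TT}) to define $LB(o)$ whenever the means of $|B|$ on the spheres around $o$ are bounded.

\smallskip\noindent\emph{Step 1. If $B$ is such a TT eigentensor and $B(o)=0$, then $LB(o)=0$.}
The value $LB(o)$ depends only on the components of $B$ under $O(m)$ which have the type of the spherical harmonics of degree $0$ or $2$. So assume that $B$ has one of these types and that $B\neq0$. It is real analytic. Let $b$ be its lowest Taylor term in normal coordinates, of degree $k\geq1$. Then $b$ is a harmonic TT polynomial tensor on $\R^m$ of the same type.

The polynomial $b_{ij}x^ix^j$ is harmonic of degree $k+2>2$, so it vanishes. The vector field $b_{ij}x^j$ is then tangent to the spheres and divergence free. By Frobenius reciprocity, the vector fields of our types on $S^n$ are gradients, so this field vanishes too. Thus $b$ restricts to a TT tensor on $S^n$. Again by Frobenius reciprocity, the trace free tensors of our types on $S^n$ are trace free Hessians, which are $L^2$-orthogonal to TT tensors. Hence $b=0$, a contradiction.

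It follows from Step 1 and Schur's lemma that $LB(o)=-c\varrho B(o)$, with $\varrho$ depending only on $\l$. We can compute $\varrho$ on any eigentensor with $B(o)\neq0$.

\smallskip\noindent\emph{Step 2. Plane waves.}
Use the upper half-space $\{(w,t):\ w\in\R^n,\ t>0\}$, with $o=(0,1)$. Fix a nonzero trace free symmetric $n\times n$ matrix $a$. For a function $F$ of $t$, the tensor
\[
A_F:=F(t)\,t^2\sum a_{ij}\,\pp_{w_i}\otimes\pp_{w_j}
\]
is TT, and $\nabla^*\nabla A_{t^s}=(s(n-s)+2)A_{t^s}$. For $0\leq{\rm Re}\,s\leq n$, the function $|t^s|$ is superharmonic, so its spherical means are bounded. By (\ref{L-TT}), there is a finite absolutely continuous signed measure $\mu$ on $(0,+\infty)$ with
\[
\langle LA_F(o),A_1(o)\rangle=-c|a|^2\int F\,d\mu.
\]
So the multiplier for $\l=s(n-s)+2$ is $\varrho(s)=\int t^s\,d\mu$, and $\varrho(s)=\varrho(n-s)$.

\smallskip\noindent\emph{Step 3. The measure $\mu$ is positive.}
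Let $F\geq0$ have compact support, and put $\square:=\sum a_{ij}\pp_{w_i}\pp_{w_j}$. Since $a$ is trace free, $\langle A_F,\nabla^2f\rangle=Ft^2\,\square f$ for any function $f$. Since $q=(|w|^2+t^2+1)/2t$, a function of $q$ satisfies
\[
\square f=t^{-2}\,\frac{d^2f}{dq^2}\,a(w,w).
\]
Horizontal derivatives of $G$ and $W_0$ in $x$ are minus their derivatives in $w$. After one integration by parts in $w$, the first term of (\ref{L-TT}), paired with $A_1(o)$, is
\[
-2\int F(t)\,t^{2-m}\int_{\R^n}(\square G)(\square W_0)\,dw\,dt.
\]
This is nonpositive, by the convexity of $G$ and $W_0$ in $q$.

In the second term, we may renormalize the kernels and the measure by functions of $\xi$, which does not change $J$. Up to positive constants, $k_\xi(w,t)$ becomes $p_t(w-\xi)$ with $p_t(w)=t^n(|w|^2+t^2)^{-n}$, the measure becomes $d\xi$, and $\Theta$ becomes $|\xi-\eta|^{-2n}$. We have
\[
\int_{\R^n}a\big(\nabla_wp_t(w-\xi),\nabla_wp_t(w-\eta)\big)\,dw=-\square(p_t*p_t)(\xi-\eta).
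\]
The corresponding integral of absolute values is $O((1+|\xi-\eta|)^{-2n-1})$, so Fubini's theorem applies. Integrate first in $w$, then in $\xi$ with $z=\xi-\eta$ fixed. The second term, paired with $A_1(o)$, is a positive multiple of
\[
-\int F(t)\,t^{2-m}\int_{\R^n}\square(p_1*p_1)(z)\ \square(p_t*p_t)(z)\ |z|^{2n}\,dz\,dt.
\]
Each $p_t$ is a positive mixture of centered Gaussians, hence so is $p_t*p_t$. Therefore $\square(p_t*p_t)(z)$ is $a(z,z)$ times a positive function, and this term is nonpositive as well.

\smallskip\noindent\emph{Step 4. Conclusion.}
For small $\e$, the conductivity $g+\e A_1$ defines a constant multiple of the hyperbolic metric $t^{-2}\big(dt^2+(I+\e a)^{-1}(dw,dw)\big)$. Its entropy tensor is $c$ times that metric. Thus $LA_1=-cA_1$, and $\varrho(n)=\varrho(0)=1$. So $\mu$ is a probability without atoms, and $\varrho$ is strictly convex on $[0,n]$. If $\l>2$, then $0<{\rm Re}\,s<n$, and $|\varrho(s)|\leq\varrho({\rm Re}\,s)<1$.
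\end{proof}

\subsection{Conformal changes}

\begin{lem}\label{conformal}
For each $\l\geq0$ there is $\rho\geq0$ such that $\tr L(fg)=-\rho f$ for every bounded function $f$ with $\Delta f=-\l f$.
\end{lem}

\begin{proof}
By averaging under rotations, it is enough to show that $\tr L(\varphi g)(o)\leq0$, where $\varphi=\varphi_\l$ is the spherical function. We have $\varphi(0)=1$ and $|\varphi|\leq1$. Multiplying $\s$ by a constant only adds a constant to $W$, so $Lg=0$. We may thus assume $\l>0$, and then $\varphi$ and $\varphi'$ decay exponentially.

Primes denote derivatives in $r$. By (\ref{explicit}), $W_0''=-n^2-nq\,dW_0/dq$ increases from $-c$ to $0$. The right hand side of (\ref{eq-u}) is now $\langle d\varphi,\Phi\rangle$. So the trace of the first term of (\ref{def-L}) is
\[
2\int_{\HH}G'\,W_0''\,\varphi'\,dy=-2\int_0^\infty W_0''\varphi'\,dr=2\int_0^\infty(\varphi-1)\,dW_0''\leq0.
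\]

Since $\Delta(k_\xi k_\eta)=2\langle dk_\xi,dk_\eta\rangle$, the double trace of $J$ is $\frac14\Delta_x\Delta_yZ$, where
\[
Z(x,y):=\iint\frac{k_\xi(x)k_\eta(x)\,k_\xi(y)k_\eta(y)}{\Theta_o(\xi,\eta)}\,d\nu_o\,d\nu_o=\iint\Theta_y^{-1}\,d\nu_x\,d\nu_x.
\]
By Lemma \ref{kernels} b) and (\ref{shadow}), $Z$ and its derivatives are $O(e^{-nr})$. So the trace of the second term is $-\frac14\l^2\int Z(o,y)\varphi(y)\,dy$. If $\l\leq n^2/4$, the integral is positive because $Z$ and $\varphi$ are. If $\l>n^2/4$, it is nonnegative by the Plancherel theorem, because $Z$ is a positive semidefinite kernel.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Liouville}]
The equation is a convolution equation on the group. So it holds in almost every term of a decomposition of $\pi$ as a direct integral, and we may assume that $\pi$ is irreducible. Then equivariant fields are smooth and the Casimir operator acts by a real scalar (\cite[Chapter VIII]{Kn}). Hence equivariant functions and equivariant trace free symmetric $2$-tensors are eigenvectors of $\nabla^*\nabla$. Inner products of equivariant fields are constant. We can integrate by parts as on a closed manifold, because $\HH$ has no nonzero invariant vector field. Lemmas \ref{TT} and \ref{conformal} apply to equivariant fields, by pairing with vectors of $\mathcal V$.

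Let $V=V[\bA]$ and $\bB=\bA-\DD V$. By (\ref{identities}), the equation reads
\[
c\widehat\bB+\vartheta L\bB=c\,\LL_Vg,
\]
and $\beta_g\widehat\bB=\Div\bB=0$. Differentiating the identity $\beta_{g_\s}(T_\s-cg_\s)=0$ at $\s=g$ gives $\beta_g(L\bB+c\widehat\bB)=0$. Applying $\beta_g$ to the equation, we find $PV=0$, so $V=0$. Thus $\bA$ is divergence free and $c\widehat\bA+\vartheta L\bA=0$.

Suppose $\tr\bA\neq0$. Then $\Delta\tr\bA=-\l\tr\bA$ with $\l\geq0$. Put $\phi:=\tr\bA/(n(\l+m))$. The tensor
\[
\nabla^2\phi+(\l+n)\phi\,g=\DD\big(-\tfrac12\nabla\phi\big)+\big(\tfrac\l2+n\big)\phi\,g
\]
is divergence free and has the same trace as $\bA$. So it differs from $\bA$ by a TT tensor $\bA_0$. For any equivariant TT tensor,
\begin{equation}\label{Bochner}
|\nabla\bA_0|^2\geq\sum\langle\nabla_i\bA_{0,jk},\nabla_j\bA_{0,ik}\rangle=m|\bA_0|^2,
\end{equation}
by integration by parts. Its eigenvalue is therefore at least $m>2$, and $\tr L\bA_0=0$ by Lemma \ref{TT}. Take the trace of the equation and use (\ref{natural}) and Lemma \ref{conformal}:
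\[
\Big(-\frac{2cn(\l+m)}{m-2}+\vartheta c\l-\vartheta\rho\big(\tfrac\l2+n\big)\Big)\phi=0.
\]
The coefficient is negative since $2n>m-2$. This contradicts $\phi\neq0$.

Hence $\bA$ is TT. By (\ref{Bochner}) and Lemma \ref{TT}, $c(1-\vartheta\varrho)\bA=0$ with $|\varrho|<1$. So $\bA=0$.
\end{proof}

\section{Almost hyperbolic manifolds}

Let $(M,g_0)$ be a closed manifold whose universal cover $X$ is $\e$-hyperbolic. We identify tensors on $M$ with their lifts. Let $\BB$ be the space of $C^{2,\alpha}$ symmetric $2$-tensors on $M$, with the norm
\[
\|A\|:=\Big(\int_M|A|_x^2\,dx\Big)^{1/2}.
\]
We prove two estimates in this norm, both uniform in $M$.

\subsection{Invertibility of the linearized operator}

\begin{prop}\label{invert}
There is $C_0=C_0(m,\alpha)$ such that, for $\e$ small enough, $\NN'(0)$ is invertible on $\BB$ and $\|\NN'(0)^{-1}\|\leq C_0$. Moreover, if $\e$ and $\|A_0\|_\infty$ are small enough in terms of $m$ and $\alpha$, then $\|\NN'(A_0)-\NN'(0)\|\leq1/(2C_0)$.
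\end{prop}

\begin{proof}
Fix $o\in\HH$ and a frame at $o$. For an orthonormal frame $u$ at $x\in X$, let $\psi_u:=\exp_x\circ\,u\circ\exp_o^{-1}:\HH\to X$. As $\e\to0$, the metrics $\psi_u^*g_0$ converge to the hyperbolic metric in $C^4_{\rm loc}$, uniformly in $X$ and $u$. Let $A^u$ be $\psi_u^*A$, multiplied by a radial cutoff function equal to $1$ on $B(o,R_0)$ and to $0$ outside $B(o,R_0+1)$.

Let $R_0=R_0(\e)$ tend to infinity slowly enough as $\e\to0$. Then, for $\|A_0\|_\infty\leq\e$,
\begin{equation}\label{local}
\big|\psi_u^*(\NN'(A_0)A)-\QQ_1A^u\big|_o\leq\delta(\e)\,\KK(|A|)(x),\qquad\lim_{\e\to0}\delta(\e)=0.
\end{equation}
Indeed, by (\ref{L-bound}) the part of $A$ that was cut off contributes at most $Ce^{-\kappa R_0}\KK(|A|)(x)$. For fixed $R_0$, the remaining part is handled by Proposition \ref{diff} ii). Applying (\ref{local}) to $A_0$ and to $0$ shows that $\|\NN'(A_0)-\NN'(0)\|\to0$ with $\e$. This will give the second assertion.

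Set $\NN'_\vartheta A:=(1-\vartheta)c\widehat A+\vartheta\NN'(0)A$. The operator $\NN'_0$ is invertible. By the method of continuity, it suffices to prove $\|A\|\leq C_0\|\NN_\vartheta'A\|$ for all $\vartheta\in[0,1]$ when $\e$ is small. If this fails, there are manifolds $M_j$ with $\e_j\to0$, numbers $\vartheta_j\to\vartheta$, and tensors $A_j$ with
\[
\|A_j\|=1,\qquad\|\NN'_{\vartheta_j}A_j\|\to0.
\]

Let $du$ be the Liouville measure on the orthonormal frame bundle of $M_j$, normalized to project to the volume. It is invariant under $O(m)$ and under the frame flows. Consequently,
\begin{equation}\label{moments}
\sup_{y\in\HH}\int|A^u_j|_y^2\,du\leq C,\qquad\int|A_j^u|_o^2\,du\geq C^{-1},\qquad\int|\QQ_{\vartheta_j}A_j^u|_o^2\,du\to0.
\end{equation}
The last statement comes from (\ref{local}). For every $\delta>0$ we have the interpolation inequality $|A|'_y\leq\delta|A|_y+C_\delta\|A\|_{L^2(B(y,1))}$. Insert it in (\ref{smoothing}), take norms in $L^2(du)$ and use (\ref{moments}):
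\[
1\leq o(1)+C\delta+C_\delta\|A_j\|_{L^2(M_j)}.
\]
So $\|A_j\|_{L^2(M_j)}$ is bounded below.

Consider the positive semidefinite kernels on $\HH$
\[
\mathcal C_j(y,z):=\int A_j^u(y)\otimes A_j^u(z)\,du.
\]
By (\ref{moments}), their mixed $C^{2,\alpha}$ norms are bounded. A subsequence converges to a positive semidefinite kernel $\mathcal C$, in $C^2_{\rm loc}$ in each variable, and $\mathcal C(o,o)\neq0$. This kernel is invariant under $O(m)$. Let $\gamma$ be the transvection along a geodesic from $o$, and let $u\mapsto u'$ be the corresponding frame flow. Then $\psi_{u'}^{-1}\circ\psi_u\circ\gamma$ tends to the identity in $C^1_{\rm loc}$, uniformly in $u$. Since $du'=du$, the kernel $\mathcal C$ is invariant under $\gamma$, hence under ${\rm Isom}(\HH)$.

The Gelfand--Naimark--Segal construction gives a unitary representation and a nonzero equivariant tensor $\bA$ of class $C^{2,\alpha}$ with $\mathcal C(y,z)=\langle\bA(y),\bA(z)\rangle$. We may assume that the components of the $\bA(z)$ span a dense subspace. By (\ref{moments}), $\QQ_{\vartheta_j}\mathcal C_j(\cdot,z)(o)\to0$ for each $z$. By (\ref{smoothing}) and dominated convergence, $\QQ_\vartheta\,\mathcal C(\cdot,z)(o)=0$. Therefore $\QQ_\vartheta\bA$ vanishes at $o$, and everywhere by equivariance. This contradicts Proposition \ref{Liouville}.
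\end{proof}

\subsection{The entropy tensor of an almost hyperbolic metric}

Since $T$ is not local, $\NN(0)=T_{g_0}-cg_0$ need not vanish where the curvature is $-1$. It is nevertheless controlled by $\dd$.

\begin{prop}\label{error}
If $\sup\dd$ is small enough, then $|T_{g_0}-cg_0|_x\leq C\,\KK\dd(x)$ for all $x\in X$. In particular, $\|\NN(0)\|\leq C\|\dd\|_{L^2(M)}$.
\end{prop}

\begin{proof}
We join $g_0$ to a hyperbolic metric by a path of backgrounds. Let $\e=\sup\dd$. In polar coordinates $(r,\theta)$ around $x$, write $g_0=dr^2+\sinh^2r\ \gamma_r$, where $\gamma_r$ is a metric on $S^n$ and $\gamma_0$ is round. Put
\[
E:=\nabla^2r-\coth r\,(g_0-dr^2)=\tfrac12\sinh^2r\ \pp_r\gamma_r.
\]
By comparison, $|E|\leq C\e$. The Riccati equation reads
\[
\nabla_{\pp_r}E+2\coth r\,E+E^2=-(R-R_{-1})(\cdot,\pp_r)\pp_r.
\]
Differentiate it $j$ times. Commuting $\nabla^j$ with $\nabla_{\pp_r}$ produces lower order terms, and terms in which $-\nabla^2r\leq0$ acts on $\nabla^jE$. By induction, for $j\leq7$ and $r\geq1$,
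\[
\pp_r|\nabla^jE|\leq-|\nabla^jE|+C\sum_{i<j}|\nabla^iE|+C\sum_{i\leq j}|\nabla^i(R-R_{-1})|.
\]
At $r=1$, these derivatives are $O(\dd(x))$ by the Jacobi equation. Rays from $x$ which are close at radius $t$ are closer at smaller radii. Hence, for $t\geq2$, the $C^7$ norm of $E$ on the part of $B((t,\theta),4)$ where $r\geq t$ is at most $Cf(t,\theta)$, with
\[
f(t,\theta):=e^{-t/2}\dd(x)+\int_1^te^{-(t-s)/2}\,\dd(s,\theta)\,ds\leq C\e.
\]

Fix a smooth function $\chi$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,+\infty)$. For $t\geq2$, define $g^t:=dr^2+\sinh^2r\ \gamma^t_r$ by
\[
\gamma^t_0=\gamma_0,\qquad\pp_r\gamma_r^t=\chi(r-t)\,\pp_r\gamma_r.
\]
This metric equals $g_0$ for $r\leq t$, and is $C\e$-close to it in $C^7$ for $r\leq t+1$. For $r\geq t+1$ it is a warped product, in which $R-R_{-1}$ and its derivatives are bounded by $C$ times their values at $r=t+1$. So $g^t$ is a $C\e$-hyperbolic background.

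The metric $g^2$ is at distance $O(\dd(x))$, in the norm $\|\cdot\|_\infty$, from the hyperbolic metric $dr^2+\sinh^2r\ \gamma_0$. By Proposition \ref{diff},
\[
|T_{g^2}-cg_0|_x\leq C\dd(x),\qquad\lim_{t\to\infty}|T_{g^t}-T_{g_0}|_x=0.
\]
The tensor $\pp_tg^t$ is supported in $\{r\geq t\}$. For $r\geq t+1$ it is $\sinh^2r$ times a fixed tensor on $S^n$. So $|\pp_tg^t|_{(r,\theta)}\leq Cf(t,\theta)$, the norm being taken for $g^t$.

Let $\mathcal J(r,\theta)\,dr\,d\theta$ be the volume element of $g_0$. That of $g^t$ is at most $Ce^{n(r-t)}\mathcal J(t,\theta)\,dr\,d\theta$ for $r\geq t-1$. Applying Proposition \ref{diff} iii) and (\ref{L-bound}) with background $g^t$, we obtain
\[
|\pp_tT_{g^t}|_x\leq Ce^{-(n+\kappa)t}\int_{S^n}f(t,\theta)\mathcal J(t,\theta)\,d\theta.
\]
Integrate over $t\geq2$, using $\mathcal J(t,\theta)\leq Ce^{(n+\kappa/2)(t-s)}\mathcal J(s,\theta)$ for $1\leq s\leq t$. The result is at most $C\dd(x)+C\,\KK\dd(x)$. Finally $\dd(x)\leq C\,\KK\dd(x)$, because $\dd\geq\dd(x)$ on a ball of radius $10$ containing $x$.
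\end{proof}

\section{Doubling along almost orthogonal hypersurfaces}

In this section, $m\geq4$ and we prove Theorem \ref{examples}.

\subsection{Two hypersurfaces with a prescribed intersection}

Let $\HH$ be the hyperboloid of the form $-\sqrt2x_0^2+x_1^2+\dots+x_m^2$. Let $\Lambda$ be the group of its isometries which have entries in $\Z[\sqrt2]$ and are congruent to the identity modulo $3$. This is a torsion free cocompact arithmetic lattice of simplest type. By Bergeron, Haglund and Wise (\cite[Theorem 1.4 and Corollary 1.12]{BHW}), every convex cocompact subgroup of $\Lambda$ is \emph{separable}: it is an intersection of subgroups of finite index.

For an integer $j\geq2$, consider
\[
\widetilde\Sigma:=\{x_{m-1}=x_m=0\},\qquad H_1:=\{x_m=0\},\qquad H_2:=\{x_m=jx_{m-1}\}.
\]
The two hyperplanes meet along $\widetilde\Sigma$ at the angle $\theta_j=\arctan j\in(\pi/3,\pi/2)$. These three subspaces are rational, so their stabilizers $\Lambda_0,\Lambda_1,\Lambda_2$ act cocompactly on them. By the congruence condition, the stabilizers fix the normal vectors of the respective subspaces. In particular $\Lambda_0\subset\Lambda_1\cap\Lambda_2$. The closed manifold $\Sigma:=\widetilde\Sigma/\Lambda_0$ \emph{does not depend on $j$}.

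\begin{lem}\label{cover}
There is a finite cover $N$ of $\HH/\Lambda$ with closed connected two-sided embedded totally geodesic hypersurfaces $F_1,F_2$ which meet exactly along $\Sigma$, at the angle $\theta_j$. In the universal cover, disjoint lifts of $F_1,F_2,\Sigma$ are at distance at least $20+j$ from each other.
\end{lem}

\begin{proof}
Let $D$ be large. Since $\Lambda_0$ is separable, there are subgroups $\Lambda_i'\subset\Lambda_i$ of finite index, containing $\Lambda_0$, such that distinct $\Lambda_i'$-translates of $\widetilde\Sigma$ are at distance at least $D$. Put $F_i:=H_i/\Lambda_i'$ and $Y:=F_1\cup_\Sigma F_2$. The universal cover $\widetilde Y$ is a tree of hyperplanes, and it has a natural $\pi_1(Y)$-equivariant map to $\HH$.

A geodesic of $\widetilde Y$ is sent to a broken geodesic, whose segments between two breaks have length at least $D$. At a break, the two unit vectors pointing away from it have opposite components along $\Sigma$. Their inner product is thus at most $\cos\theta_j$, and they make an angle at least $\pi/3$. For $D$ large, such a path of length $\ell>0$ has distinct endpoints, at distance at least $\ell/2-C$. So $\widetilde Y\to\HH$ is an injective quasi-isometric embedding, and $\pi_1(Y)$ is a convex cocompact subgroup of $\Lambda$. If $D$ is large enough, disjoint lifts of $F_1,F_2,\Sigma$ in $\widetilde Y$ are at distance at least $20+j$ in $\HH$.

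Only finitely many double cosets of $\pi_1(Y)$ in $\Lambda$ move $\widetilde Y$ to within distance $20+j$ of itself. By separability, some subgroup $\Lambda'\supset\pi_1(Y)$ of finite index avoids all the nontrivial ones. Take $N:=\HH/\Lambda'$.
\end{proof}

\subsection{The doubles}

Cut $N$ along $Y=F_1\cup F_2$. We get a compact hyperbolic manifold with corners $\Omega$, possibly disconnected. Its boundary is $\pp_1\Omega\cup\pp_2\Omega$, where $\pp_i\Omega$ comes from $F_i$. Its corners are four copies of $\Sigma$, with angles $\theta_j,\pi-\theta_j,\theta_j,\pi-\theta_j$. Every component of $\Omega$ contains a corner. Let $s_1,s_2$ generate $(\Z/2)^2$, and form the closed manifold
\[
\widehat M:=\big(\Omega\times(\Z/2)^2\big)\big/\sim,\qquad(x,\gamma)\sim(x,\gamma s_i)\ \mbox{ for }x\in\pp_i\Omega.
\]
It is hyperbolic outside four copies of $\Sigma$. Around a corner of angle $\theta'$, for $r\leq10$, its metric is
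\[
dr^2+\beta^2\sinh^2r\,d\phi^2+\cosh^2r\,g_\Sigma,\qquad\phi\in\R/2\pi\Z,\quad\beta=2\theta'/\pi=1+O(1/j).
\]
Replace $\beta$ by $1+(\beta-1)(1-\chi(r-1))$, with $\chi$ as in Section 4. This gives a smooth $(\Z/2)^2$-invariant metric $g_j$. The function $\dd$ is $O(1/j)$ and is supported within distance $12$ of four copies of $\Sigma$, a set of volume at most $C\Vol(\Sigma)$. Hence
\begin{equation}\label{small}
\e(g_j)=O(1/j).
\end{equation}

The injectivity radius is bounded below independently of $j$. For $r\leq5$, this follows from the formula for the metric. Elsewhere, a unit ball in the universal cover of $N$ meets at most one lift of $F_1$ or $F_2$, and $N$ covers the fixed manifold $\HH/\Lambda$. Each component of $\widehat M$ contains a tube of radius $j/2$ around a copy of $\Sigma$, so its volume tends to infinity with $j$. Theorem \ref{examples} now follows from the next proposition.

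\begin{prop}
For $j$ large, some component $M_j$ of $\widehat M$ is not homotopy equivalent to a closed locally symmetric manifold.
\end{prop}

\begin{proof}
Suppose the contrary. We will straighten the corners of $\Omega$ without changing its faces.

Fix a component $\Omega_0$ of $\Omega$. Let $X$ be the universal cover of the corresponding component of $(\widehat M,g_j)$, and let $\Gamma$ be the group of all lifts of $(\Z/2)^2$ to $X$. The lifts of the fixed sets of $s_1,s_2$ are totally geodesic hypersurfaces, which we call \emph{walls}. Each wall is isometric to $\mathbb H^{m-1}$, since the smoothing did not change its metric. Each is the fixed set of a reflection in $\Gamma$, and its stabilizer acts cocompactly on it. Two distinct walls either meet orthogonally or have disjoint closures in $X\cup\pp X$.

The group $\Gamma$ is hyperbolic and $X$ is contractible. So the symmetric space $X'$ given by our assumption is negatively curved, of dimension $m$. By Mostow's theorem (\cite{Mos}), $\Gamma$ acts properly and cocompactly on $X'$ by isometries, and there is an equivariant homeomorphism $\pp X\to\pp X'$. The reflection in a wall $H$ fixes a sphere of codimension one in $\pp X'$. Therefore it fixes a totally geodesic hypersurface $H'$ of $X'$. It follows that $X'=\HH$, after scaling.

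Since $m-1\geq3$, Mostow's theorem applies to the stabilizer of $H$: the boundary map extends to an isometry $f_H:H\to H'$. If two walls $H,H_*$ meet, their reflections commute, so $H'$ and $H_*'$ are orthogonal. The maps $f_H$ and $f_{H_*}$ then agree on $H\cap H_*$, as they have the same boundary values. Disjoint walls correspond to disjoint hyperplanes. Half-spaces correspond to each other through their boundaries at infinity.

The universal cover of $\Omega_0$ is an intersection of half-spaces of $X$. The corresponding half-spaces of $X'$ intersect in a convex polyhedron with right angles. The maps $f_H$ combine into a $\pi_1(\Omega_0)$-equivariant homeomorphism between the boundaries of the two polyhedra, isometric on each face. Let $\Omega_0'$ be the quotient of the second polyhedron by $\pi_1(\Omega_0)$. Both polyhedra are contractible, so the homeomorphism $\pp\Omega_0\to\pp\Omega_0'$ extends to a homotopy equivalence $\Omega_0\to\Omega_0'$. In particular $H_m(\Omega_0',\pp\Omega_0';\Z/2)\neq0$, and $\Omega_0'$ is compact.

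Do this for every component, and glue the manifolds $\Omega_0'$ along their faces in the way the $\Omega_0$ are glued in $N$. Four right angles meet along $\Sigma$. So the result is a closed hyperbolic manifold $N'$ containing $Y$, in which $F_1$ and $F_2$ are totally geodesic and orthogonal. The maps $\Omega_0\to\Omega_0'$ define a homotopy equivalence $N\to N'$ which is the identity on $Y$. By Mostow's theorem, it is homotopic to an isometry. The hyperplane $H_i$ is determined by the limit set of $\pi_1(F_i)$, so this isometry respects the angle between $F_1$ and $F_2$. Hence $\theta_j=\pi/2$, which is false.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{EL}]
Take the lift of $g$ as background, and write $g^\l=g_{\s^\l}$ for small $\l$. Then $\s^\l$ is a $C^1$ curve in $C^{2,\alpha}(M)$, with initial velocity $A=-S+\frac12(\tr S)g$. By Proposition \ref{diff} and (\ref{G-decay}), $\s\mapsto T_\s$ is a $C^1$ map on $C^{2,\alpha}(M)$. By Proposition \ref{basic} iii),
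\[
h(g^\l)\Vol(M,g^\l)=\int_M\langle\s^\l,T_{\s^\l}\rangle\,d\Vol_g.
\]
The derivative at $0$ is therefore $\int_M\langle A,T_g\rangle+\int_M\langle g,L_gA\rangle$.

The Schwartz kernel of $L_g$ on $\M$ is $-2\,d_xd_yG\otimes\Phi-J$, symmetrized in the indices at $x$ and in those at $y$. It is symmetric in $x$ and $y$, and it is absolutely integrable away from the diagonal. So $L_g$ is a symmetric operator on $M$. Also $L_gg=0$, because $T$ is invariant under scaling. The second integral thus vanishes, and we get the stated formula.

It follows that $g$ is critical if and only if $T_g-\frac12(\tr T_g)g$ is a constant multiple of $g$. As $m\neq2$, this means that $T_g$ is a constant multiple of $g$. The constant is $h(g)/m$, by Proposition \ref{basic} iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{perturb}]
The lower bound on the injectivity radius gives $\|A\|_\infty\leq C(\iota)\|A\|$ on $\BB$. By Proposition \ref{error}, $\|\NN(0)\|\leq C\e(g_0)$. Let $\e_0$ be small. By Proposition \ref{invert}, the map
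\[
A\longmapsto A-\NN'(0)^{-1}\NN(A)
\]
is a contraction of ratio $1/2$ of the closed ball of radius $2C_0\|\NN(0)\|$ in $\BB$. Its fixed point satisfies $\NN(A)=0$ and $\|A\|_\infty\leq C\e(g_0)$. Put $\s=g_0+A$, $g=g_\s$ and $V=V[A]$, so that
\[
T_g-cg=c\,\LL_Vg_0.
\]

By Proposition \ref{basic} ii), $\beta_g(\LL_Vg_0)=0$. Comparing with (\ref{identities}), we get
\[
\|V\|_{C^{2,\alpha}}\leq C\|PV\|_{C^{0,\alpha}}\leq C\|A\|_\infty\|V\|_{C^{2,\alpha}}.
\]
For $\e_0$ small this forces $V=0$. Hence $T_g=cg$ and $\Div\s=PV=0$.

It remains to see that $g$ is smooth. Since $\Div\s=0$, harmonic functions satisfy $\s^{ij}\nabla_i\nabla_ju=0$. If $\s$ is $C^{k,\alpha}$, they are $C^{k+2,\alpha}$, and $T_g$ is $C^{k+1,\alpha}$. Then $g=T_g/c$ and $\s$ are $C^{k+1,\alpha}$. By induction $g$ is smooth. It is negatively curved, being $C^2$-close to $g_0$, and it is critical by Theorem \ref{EL}.
\end{proof}

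\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{perturb} to the manifolds $(M_j,g_j)$ of Theorem \ref{examples}, for $j$ large. We obtain smooth critical metrics whose curvature is $-1+O(\e(g_j))$, and $M_j$ is not homotopy equivalent to a closed locally symmetric manifold. With these curvature bounds, the simplicial volume is at least a fixed multiple of the volume (\cite{Gr}). So it tends to infinity, and the $M_j$ have infinitely many homotopy types.
\end{proof}

\begin{thebibliography}{BHW}

\bibitem[\bf Ag]{Ag} I. Agol, Systoles of hyperbolic 4-manifolds, arXiv:math/0612290.

\bibitem[\bf An]{An} A. Ancona, Negatively curved manifolds, elliptic operators, and the Martin boundary, \emph{Ann. of Math.} (2) {\bf 125} (1987), 495--536.

\bibitem[\bf AS]{AS} M. Anderson and R. Schoen, Positive harmonic functions on complete manifolds of negative curvature, \emph{Ann. of Math.} (2) {\bf 121} (1985), 429--461.

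\bibitem[\bf BHW]{BHW} N. Bergeron, F. Haglund and D. Wise, Hyperplane sections in arithmetic hyperbolic manifolds, \emph{J. London Math. Soc.} (2) {\bf 83} (2011), 431--448.

\bibitem[\bf BEH]{BEH} K. Butt, A. Erchenko and T. Humbert, Variations of the harmonic entropy and linear drift on negatively curved surfaces, arXiv:2610.36354.

\bibitem[\bf FP]{FP} J. Fine and B. Premoselli, Examples of compact Einstein four-manifolds with negative curvature, \emph{J. Amer. Math. Soc.} {\bf 33} (2020), 991--1038.

\bibitem[\bf Fl]{Fl} L. Flaminio, Local entropy rigidity for hyperbolic manifolds, \emph{Comm. Anal. Geom.} {\bf 3} (1995), 555--596.

\bibitem[\bf Gr]{Gr} M. Gromov, Volume and bounded cohomology, \emph{Publ. Math. IH\'ES} {\bf 56} (1982), 5--99.

\bibitem[\bf GT]{GT} M. Gromov and W. Thurston, Pinching constants for hyperbolic manifolds, \emph{Invent. Math.} {\bf 89} (1987), 1--12.

\bibitem[\bf HJ1]{HJ1} U. Hamenst\"adt and F. J\"ackel, Stability of Einstein metrics and effective hyperbolization in large Hempel distance, arXiv:2206.10438.

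\bibitem[\bf HJ2]{HJ2} U. Hamenst\"adt and F. J\"ackel, Negatively curved Einstein metrics on Gromov--Thurston manifolds, arXiv:2411.12956.

\bibitem[\bf K]{K} V. A. Kaimanovich, Brownian motion and harmonic functions on covering manifolds. An entropic approach, \emph{Soviet Math. Dokl.} {\bf 33} (1986), 812--816.

\bibitem[\bf KKW]{KKW} A. Katok, G. Knieper and H. Weiss, Formulas for the derivative and critical points of topological entropy for Anosov and geodesic flows, \emph{Comm. Math. Phys.} {\bf 138} (1991), 19--31.

\bibitem[\bf Kn]{Kn} A. W. Knapp, \emph{Representation Theory of Semisimple Groups}, Princeton University Press, 1986.

\bibitem[\bf LS1]{LS1} F. Ledrappier and L. Shu, Differentiating the stochastic entropy for compact negatively curved spaces under conformal changes, \emph{Ann. Inst. Fourier} {\bf 67} (2017), 1115--1183; arXiv:1309.5182.

\bibitem[\bf LS2]{LS2} F. Ledrappier and L. Shu, The regularity of the linear drift in negatively curved spaces, \emph{Mem. Amer. Math. Soc.} {\bf 281} (2023); arXiv:1711.02859.

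\bibitem[\bf Moh]{Moh} O. Mohsen, Le bas du spectre d'une vari\'et\'e hyperbolique est un point selle, \emph{Ann. Sci. \'Ecole Norm. Sup.} (4) {\bf 40} (2007), 191--207.

\bibitem[\bf Mos]{Mos} G. D. Mostow, \emph{Strong Rigidity of Locally Symmetric Spaces}, Ann. of Math. Studies {\bf 78}, Princeton University Press, 1973.

\bibitem[\bf Na]{Na} L. Na\"im, Sur le r\^ole de la fronti\`ere de R. S. Martin dans la th\'eorie du potentiel, \emph{Ann. Inst. Fourier} {\bf 7} (1957), 183--281.

\bibitem[\bf O]{O} OpenAI, Entropy equality and local symmetry in negative curvature, preprint, September 2026, github.com/openai/math.

\end{thebibliography}
\end{document}
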